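\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}

\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bb}{b_1^{(2)}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\stab}{\operatorname{stab}}

\title{Relative hyperbolicity and $\ell^2$-cohomology of special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the fundamental group of a compact special cube complex is hyperbolic relative to its maximal non-cyclic subgroups with vanishing first $\ell^2$-Betti number. In particular, it is relatively hyperbolic whenever its own first $\ell^2$-Betti number is positive. More generally, we show that the $\ell^2$-closure of any subgroup is convex-cocompact and $\ell^2$-independent. These results apply to every graph braid group.
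\end{abstract}

\tableofcontents

\section{Introduction}

A group is \emph{special} if it is the fundamental group of a compact cube complex which is special in the sense of Haglund and Wise \cite{HW}. Right-angled Artin groups are special, and right-angled Coxeter groups and cubulated hyperbolic groups \cite{AgolHaken} are virtually so. A further family comes from configuration spaces. Given a finite connected graph $\Gamma$ and an integer $n \geq 1$, the \emph{graph braid group} $B_n(\Gamma)$ is the fundamental group of the space of $n$-element subsets of $\Gamma$, and it is special \cite{CW, GenBraid}.

In \cite{GenBraid}, Genevois classified the graph braid groups which are hyperbolic, toral relatively hyperbolic or acylindrically hyperbolic, and asked which ones are relatively hyperbolic. (Here \emph{relatively hyperbolic} means hyperbolic relative to a finite, possibly empty, collection of proper subgroups.) There is a criterion for a special group to be hyperbolic relative to a \emph{given} collection of subgroups \cite{GenRH}, and the difficulty is to find the collection. For Coxeter groups it can be read from the defining graph \cite{BHS}. For graph braid groups, Berlyne \cite{Berlyne} and An and Oh \cite{AnOh} showed that braid groups of subgraphs do not suffice. The purpose of this article is to construct a canonical peripheral structure for every special group, using its first $\ell^2$-cohomology.

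Our main result is the following, where $\bb$ denotes the first $\ell^2$-Betti number.

\begin{thm}\label{thm:canonical}
Let $G$ be a special group, and let $\mathcal{P}$ be the set of subgroups which are maximal among the non-cyclic subgroups $H \leq G$ satisfying $\bb(H)=0$.
\begin{itemize}
\item Every non-cyclic subgroup $H$ with $\bb(H)=0$ lies in a unique member of $\mathcal{P}$.
\item The members of $\mathcal{P}$ are convex-cocompact and form finitely many conjugacy classes.
\item $G$ is hyperbolic relative to any set of representatives of these classes.
\end{itemize}
\end{thm}

A group \emph{algebraically fibres} if it surjects onto $\Z$ with finitely generated kernel. By a theorem of Kielak \cite{Kielak}, the members of $\mathcal{P}$ virtually algebraically fibre. So every special group is hyperbolic relative to a canonical family of virtually fibred subgroups. Of course, this family is $\{G\}$ when $G$ is non-cyclic and $\bb(G)=0$. In the other case we get a numerical criterion.

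\begin{thm}\label{thm:positive}
A virtually special group $G$ with $\bb(G)>0$ is relatively hyperbolic. Consequently, an infinite virtually special group is relatively hyperbolic or virtually algebraically fibres.
\end{thm}

This applies, for instance, to virtually special groups of deficiency at least two, and to compact special square complexes of negative Euler characteristic.

Next, we show that the same picture holds relative to an arbitrary subgroup, which need not be finitely generated. Following Antol\'in and Jaikin-Zapirain \cite{AJZ}, a subgroup is \emph{$\ell^2$-independent} if its first $\ell^2$-homology injects into that of the ambient group; see Section \ref{section:cocycles}.

\begin{thm}\label{thm:closure}
Let $G$ be a special group and $H \leq G$ a non-trivial subgroup. Among the subgroups containing $H$ whose first $\ell^2$-Betti number is as small as possible, there is one, denoted by $\overline{H}$, which contains all the others. It is malnormal, convex-cocompact and $\ell^2$-independent, and $G$ is hyperbolic relative to a finite collection which includes $\overline{H}$.
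\end{thm}

We call $\overline{H}$ the \emph{$\ell^2$-closure} of $H$. It is proper as soon as $\bb(H)<\bb(G)$. For example, any $\bb(G)$ elements of $G$, when $\bb(G)>0$, lie in a proper malnormal convex-cocompact subgroup.

Finally, we come back to graph braid groups.

\begin{thm}\label{thm:braid}
Let $\Gamma$ be a finite connected graph, with first Betti number $\beta$.
\begin{itemize}
\item For every $n \geq 1$, the group $B_n(\Gamma)$ is hyperbolic relative to finitely many virtually algebraically fibred subgroups, which are proper if $\bb(B_n(\Gamma))>0$.
\item The group $B_2(\Gamma)$ is relatively hyperbolic whenever
$$(\beta-1)(\beta-2) < \sum_{v \in V(\Gamma)} (\deg v-1)(\deg v-2).$$
\end{itemize}
\end{thm}

This does not fully answer Genevois' question. A relatively hyperbolic special group may have $\bb=0$, as closed hyperbolic $3$-manifolds show, and our results say nothing about that case.

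Let us describe the closest earlier work. Peterson and Thom \cite{PT} studied the zero sets of $\ell^2$-cocycles in arbitrary groups. The malnormality of these subgroups, and the existence of maximal subgroups with $\bb=0$, go back to their article; our contribution is their finiteness and their geometry. Osin \cite{Osin} proved that a finitely presented virtually indicable group with $\bb>0$ is acylindrically hyperbolic, and Theorem \ref{thm:positive} strengthens this for virtually special groups. For free groups, Theorem \ref{thm:closure} is essentially Jaikin-Zapirain's theorem that free groups are $L^2$-subgroup rigid \cite{JZrigid}. An analogue of Theorem \ref{thm:canonical} for finitely generated mapping tori of free groups is due to Linton \cite{Linton}.

Our proofs borrow two tools from the study of free groups: finite-rank commutators, as used by Linnell \cite{Linnell} and by Duchamp and Reutenauer \cite{DR}, and leading terms for an order, as used by Mineyev \cite{Mineyev}. Cocycles define an affine action of $G$ over a division ring of formal series. The difference of two points of the affine space has a leading term, which is an element of $G$. We show that any hyperplane which cuts through the stabilisers of both points passes close to this element. Hence two points share only boundedly many hyperplanes (Proposition \ref{prop:overlap}), and our results follow from this bound.

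\section{Preliminaries}

\subsection{Special cube complexes}

We refer to \cite{Sageev, HW} for background. A CAT(0) cube complex $X$ is identified with its set of vertices, endowed with the metric $d$ of the one-skeleton. A hyperplane divides $X$ into two convex \emph{halfspaces} $\h$ and $\h^*$, and it \emph{crosses} a set if that set meets both. Only finitely many hyperplanes separate two given vertices, and a geodesic passes through each hyperplane at most once. A set and its convex hull are crossed by the same hyperplanes. If $Y$ is convex, every vertex $x$ has a unique nearest point in $Y$, its \emph{gate}. The gate map is $1$-Lipschitz, and a hyperplane separating $x$ from its gate separates $x$ from $Y$.

\begin{definition}
An action of a group $G$ on $X$ is \emph{admissible} if it is free and cocompact, and no element exchanges two complementary halfspaces. A subgroup is \emph{convex-cocompact} if it acts cocompactly on some non-empty convex subcomplex.
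\end{definition}

For an admissible action, $X$ is locally finite, and every $g \neq 1$ has an \emph{axis}, that is, a bi-infinite geodesic along which it translates \cite{Haglund}. We orient axes in the direction of translation. An axis \emph{ends in} $\h$ if some forward subray lies in $\h$, so it ends in exactly one of $\h$ and $\h^*$.

The action of a special group on the universal cover of its cube complex is admissible, and convex-cocompactness always refers to this action. A special group embeds into a right-angled Artin group \cite{HW}, so it has a total order invariant under left and right multiplication \cite{DT}. Its convex-cocompact subgroups are special \cite{HW}. We will use the following two results.

\begin{thm}[\cite{GenRH}]\label{thm:criterion}
Let $G$ be a special group and $\mathcal{H}$ a finite malnormal collection of convex-cocompact subgroups. If every non-cyclic abelian subgroup of $G$ is conjugate into a member of $\mathcal{H}$, then $G$ is hyperbolic relative to $\mathcal{H}$.
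\end{thm}

\begin{thm}[\cite{AgolRFRS, Kielak}]\label{thm:fibre}
An infinite special group with $\bb=0$ virtually algebraically fibres.
\end{thm}

\subsection{Malcev--Neumann series}

Let $G$ be a bi-ordered group. The product of two well-ordered subsets of $G$ is well-ordered, and the formal series $\sum_g a_g g$ with rational coefficients and well-ordered support form a division ring $\K$ \cite{Neumann}. Let $\D$ be the smallest division subring of $\K$ containing $\Q G$. For $h>1$, we have $(1-h)^{-1}=\sum_{n \geq 0}h^n$.

We write $\tau(u)$ for the coefficient of $1$ in a series $u$. If $u \neq 0$, its \emph{leading term} $\lead(u) \in G$ is the least element of its support; it satisfies $\lead(uv)=\lead(u)\lead(v)$. For $A \subset G$, let $\K_A$ be the set of series supported in $A$, and let $P_A : \K \to \K_A$ be the map which deletes the other terms. If $H$ is a subgroup, $\K_H$ is a division subring and $\K_{Hg}=\K_H g$. The map $P_A$ is left $\K_H$-linear if $HA=A$, and right $\K_H$-linear if $AH=A$.

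\begin{lemma}\label{lem:lead}
Let $H \leq G$, and let $U \subset \K$ be a finite-dimensional left $\K_H$-subspace. The leading terms of the non-zero elements of $U$ lie in finitely many cosets $Hg$.
\end{lemma}

\begin{proof}
Suppose that $u_1, \ldots, u_m \in U$ have leading terms in distinct cosets. If $\kappa_1, \ldots, \kappa_m \in \K_H$ are not all zero, the non-zero products $\kappa_iu_i$ have distinct leading terms, so their sum is non-zero. Hence $m \leq \dim U$.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $H \leq G$ and $A \subset G$ satisfy $HA=A$. Assume that, for every $g \in G$, the symmetric difference $A \triangle Ag$ is a finite union of cosets $Hx$. Then, for every $\theta \in \D$, the left $\K_H$-linear map
$$\delta_\theta : \K \to \K, \qquad u \mapsto P_A(u\theta)-P_A(u)\theta$$
has finite-dimensional image.
\end{lemma}

\begin{proof}
If $\theta=g \in G$, then $\delta_g(u)=P_A(ug)-P_{Ag}(ug)$ is supported in $A \triangle Ag$, and the conclusion holds. Moreover, $\delta_\theta$ depends $\Q$-linearly on $\theta$, and
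$$\delta_{\theta\theta'}(u)=\delta_{\theta'}(u\theta)+\delta_\theta(u)\theta', \qquad \delta_{\theta^{-1}}(u)=-\delta_\theta(u\theta^{-1})\theta^{-1}.$$
So the elements $\theta \in \K$ for which $\delta_\theta$ has finite rank form a division subring containing $\Q G$.
\end{proof}

\subsection{Cocycles and $\ell^2$-Betti numbers}\label{section:cocycles}

For $H \leq G$, let $Z^1(H)$ denote the right $\K$-vector space of \emph{cocycles}, that is, maps $c : H \to \K$ with $c(gh)=c(g)+gc(h)$. If $H \neq 1$, the \emph{coboundaries} $h \mapsto (1-h)u$ form a line in $Z^1(H)$. The quotient $H^1(H;\K)$ is the dual of $H_1(H;\K)$.

Bi-orderable groups are locally indicable, so their $\ell^2$-Betti numbers are dimensions of homology groups with coefficients in the Linnell division ring, which is Hughes-free \cite{JZLA}. The ring $\D$ is also Hughes-free, so the two are isomorphic by Hughes' uniqueness theorem \cite{Hughes}; see also \cite{JZuniv}. Extending scalars from $\D$ to $\K$, we obtain:

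\begin{fact}\label{fact:betti}
For every non-trivial $H \leq G$, we have $\dim_\K Z^1(H)=1+\bb(H)$ in $\mathbb{N} \cup \{\infty\}$.
\end{fact}

The subgroup $H$ is \emph{$\ell^2$-independent} if $H_1(H;\K) \to H_1(G;\K)$ is injective, or equivalently if the restriction $Z^1(G) \to Z^1(H)$ is surjective.

A cocycle on a finitely generated subgroup $H$ is determined by its values on the generators. The relations of $H$, and the vanishing of the cocycle on a given subgroup, are linear equations in these values with coefficients in $\Q H$. Gaussian elimination therefore gives:

\begin{fact}\label{fact:basis}
Let $H' \leq H \leq G$ with $H$ finitely generated, and let $\mathbb{E} \subset \K$ be a division subring containing $\Q H$. The space of cocycles on $H$ which vanish on $H'$ has a finite basis made of $\mathbb{E}$-valued cocycles.
\end{fact}

\section{Affine actions and their cubical geometry}\label{section:affine}

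Throughout this section and the next, $G$ is a bi-ordered group acting admissibly on a CAT(0) cube complex $X$, with a base vertex $x_0$. We fix cocycles $c_1, \ldots, c_k \in Z^1(G)$ with values in $\D$, and we let $G$ act on $\D^k$ by
$$g \ast p = gp+(c_1(g), \ldots, c_k(g)).$$
Thus $g \ast p-g \ast q=g(p-q)$. Since $1-g$ is invertible in $\D$ for $g \neq 1$, we have:

\begin{fact}\label{fact:fixed}
Every non-trivial element of $G$ fixes exactly one point of $\D^k$. So distinct points have trivially intersecting stabilisers, and every abelian subgroup fixes a point.
\end{fact}

Choose a $G$-equivariant map $f : X \to \D^k$, which we call a \emph{developing map}. As the action on $X$ is free, $f(x_0)$ can be prescribed arbitrarily. For an oriented edge $e$ from $x$ to $y$, set $\omega(e)=f(y)-f(x)$, so that $\omega(ge)=g\,\omega(e)$. Fix $r$ such that every edge has a translate in the ball $B(x_0,r)$. Let $\Theta \subset \D$ be the finite set consisting of $1$ and of the coordinates of the vectors $\omega(e)$, for $e$ in this ball. For a halfspace $\h$, define
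$$A(\h)=\{g \in G \mid gx_0 \in \h\}, \qquad A_r(\h)=\{g \in G \mid d(gx_0,\h) \leq r\},$$
$$M(\h)=\sum_{\theta \in \Theta} \K_{A_r(\h)}\,\theta \ \subset \K.$$
If $e \subset B(x_0,r)$ and $ge \subset \h$, then $g \in A_r(\h)$, so $\omega(ge) \in M(\h)^k$. Since $\h$ is connected, the set
$$V(\h)=f(x)+M(\h)^k \subset \K^k$$
does not depend on the vertex $x \in \h$. In particular, it contains $f(\h)$. Notice also that $M(g\h)=gM(\h)$.

\begin{lemma}\label{lem:interface}
Let $J$ be a hyperplane, $H$ its stabiliser and $\h$ one of its halfspaces. Then $M(\h)=\K_{A(\h)} \oplus W(\h)$, where $W(\h)$ is a finite-dimensional left $\K_H$-subspace of $\K_{A(\h^*)}$. Moreover, $M(\h) \cap M(\h^*)$ is finite-dimensional over $\K_H$.
\end{lemma}

\begin{proof}
The group $H$ preserves $\h$, so $M(\h)$ is a left $\K_H$-subspace. Set $A=A(\h^*)$ and $W(\h)=P_A(M(\h))$. Since $1 \in \Theta$, we have $\K_{A(\h)} \subset M(\h)$, which gives the direct sum.

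For any radius $\rho$, the elements $g$ such that $J$ crosses $B(gx_0,\rho)$ form finitely many cosets $Hg$, because $g^{-1}J$ is then one of the finitely many hyperplanes crossing $B(x_0,\rho)$. It follows that $A_r(\h) \cap A$ is a finite union of cosets. It also follows that $A$ satisfies the hypothesis of Lemma \ref{lem:rank}, since $x \in A \triangle Ag$ exactly when $J$ separates $xx_0$ from $xg^{-1}x_0$. Now, for $u \in \K_{A_r(\h)}$ and $\theta \in \Theta$,
$$P_A(u\theta)=P_A(u)\theta+\delta_\theta(u) \in \K_{A_r(\h) \cap A}\,\theta+\delta_\theta(\K).$$
Hence $W(\h)$ is finite-dimensional.

Finally, any $v \in M(\h) \cap M(\h^*)$ satisfies $v=P_{A(\h^*)}(v)+P_{A(\h)}(v) \in W(\h)+W(\h^*)$.
\end{proof}

\begin{definition}
A hyperplane with halfspaces $\h,\h^*$ is \emph{critical} for a point $p \in \D^k$ if $p \in V(\h) \cap V(\h^*)$.
\end{definition}

If $J$ is critical for $p$, then $gJ$ is critical for $g \ast p$. The next proposition is the key step of the article.

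\begin{prop}\label{prop:overlap}
There exists $N \geq 0$ such that, for all distinct $p,q \in \D^k$, at most $N$ hyperplanes are critical for both $p$ and $q$.
\end{prop}

\begin{proof}
Let $J$ be a hyperplane with halfspaces $\h,\h^*$ and stabiliser $H$. By Lemmas \ref{lem:lead} and \ref{lem:interface}, the leading terms of the non-zero elements of $M(\h) \cap M(\h^*)$ lie in finitely many cosets $Hg$. So there is $R$ such that $J$ crosses the ball $B(\lead(v)x_0,R)$ for every non-zero $v \in M(\h) \cap M(\h^*)$. Since $M(g\h)=gM(\h)$, the same $R$ works for all translates of $J$. There are finitely many orbits of hyperplanes, so we may choose $R$ independent of $J$. Let $N$ be the number of hyperplanes crossing $B(x_0,R)$.

Now let $v$ be a non-zero coordinate of $p-q$. If $J$ is critical for $p$ and $q$, then $v \in M(\h) \cap M(\h^*)$. So $J$ is one of the $N$ hyperplanes crossing $B(\lead(v)x_0,R)$.
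\end{proof}

A \emph{witness} of $p$ is a geodesic of length $N+1$ such that all the hyperplanes crossing it are critical for $p$.

\begin{lemma}\label{lem:witness}
Only finitely many $G$-orbits of points of $\D^k$ admit a witness. The witnesses of a given point $p$ form finitely many $\stab(p)$-orbits.
\end{lemma}

\begin{proof}
There are finitely many $G$-orbits of geodesics of length $N+1$, and each such geodesic witnesses at most one point by Proposition \ref{prop:overlap}. This proves the first assertion. If $\sigma$ and $g\sigma$ both witness $p$, then $g\sigma$ witnesses $p$ and $g \ast p$, so $g \in \stab(p)$. This proves the second.
\end{proof}

\section{Properties of point-stabilisers}

We keep the notation of Section \ref{section:affine}.

\subsection{Convex-cocompactness}

\begin{prop}\label{prop:convex}
For every $o \in \D^k$, the group $S=\stab(o)$ acts cocompactly on the convex hull $Y$ of $Sx_0$.
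\end{prop}

\begin{proof}
We may assume that $S \neq 1$, so that $Y$ is unbounded. Choose the developing map so that $f(x_0)=o$. Then $f$ is constant equal to $o$ on $Sx_0$. A hyperplane crossing $Y$ has a point of $Sx_0$ in each of its halfspaces, so it is critical for $o$. Every vertex of $Y$ is the endpoint of a geodesic of length $N+1$ in $Y$, and this geodesic is a witness of $o$. We conclude by Lemma \ref{lem:witness}.
\end{proof}

\subsection{Relative hyperbolicity}

In the previous proof, the developing map was adapted to the point $o$. To compare different orbits, we now fix a single developing map $f$ and use the order of $G$.

\begin{lemma}\label{lem:ray}
Let $h>1$ fix the point $p$. If an axis of $h$ ends in a halfspace $\h$, then $p \in V(\h)$.
\end{lemma}

\begin{proof}
Let $x$ be a vertex of the axis such that the forward ray from $x$ lies in $\h$. Write the oriented edges of the axis from $x$ to $hx$ as $g_1e_1, \ldots, g_me_m$, with $e_j \subset B(x_0,r)$. Since $f(hx)-p=h(f(x)-p)$, we have
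$$(1-h)(p-f(x))=f(hx)-f(x)=\sum_{j=1}^m g_j\,\omega(e_j).$$
Therefore
$$p-f(x)=\sum_{j=1}^m \Big(\sum_{n \geq 0}h^ng_j\Big)\omega(e_j).$$
Each edge $h^ng_je_j$ lies in $\h$, so $h^ng_j \in A_r(\h)$, and $p-f(x) \in M(\h)^k$.
\end{proof}

\begin{prop}\label{prop:finite}
Only finitely many $G$-orbits of points of $\D^k$ have non-cyclic stabilisers.
\end{prop}

\begin{proof}
Suppose that $S=\stab(p)$ is not cyclic, and choose $g \in S$ with $g>1$, together with an axis of $g$. We claim that every hyperplane $J$ crossing this axis is critical for $p$. Then $p$ has a witness, and Lemma \ref{lem:witness} concludes the proof.

Let $\h$ be the halfspace of $J$ in which the axis ends. By Lemma \ref{lem:ray}, it suffices to find an element $h>1$ of $S$ with an axis ending in $\h^*$. Suppose that there is none. The order is invariant under conjugation, so every axis of every element $h>1$ of $S$ ends in $s\h$ for all $s \in S$.

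For vertices $x,y$, let $\nu(x,y)$ be the number of halfspaces in the orbit $S\h$ containing $y$ but not $x$, minus the number containing $x$ but not $y$. The function $\nu$ is $S$-invariant and satisfies $\nu(x,y)+\nu(y,z)=\nu(x,z)$. Hence $\nu(s):=\nu(x,sx)$ does not depend on $x$ and defines a homomorphism $S \to \Z$.

Let $h>1$ belong to $S$, and let $x$ lie on an axis of $h$. This axis never leaves a halfspace of $S\h$, as it could not come back to it. On the other hand, $x \notin g^n\h$ for $n$ large. Indeed, this holds for any given vertex of the axis of $g$, the hyperplanes $g^nJ$ are pairwise distinct, and only finitely many of them separate that vertex from $x$. So the forward ray from $x$ enters some $g^n\h$. Consequently $\nu(h^m)>0$ for $m$ large, and $\nu(h)>0$. Thus $\nu : S \to \Z$ is injective, a contradiction.
\end{proof}

\begin{thm}\label{thm:affineRH}
Assume that $G$ is special and that $X$ is the universal cover of its cube complex. Let $p_1, \ldots, p_m \in \D^k$ lie in distinct orbits, and assume that every point with non-cyclic stabiliser lies in one of these orbits. Then $G$ is hyperbolic relative to $\{\stab(p_1), \ldots, \stab(p_m)\}$.
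\end{thm}

\begin{proof}
By Fact \ref{fact:fixed}, the collection is malnormal and contains every non-cyclic abelian subgroup up to conjugacy. Its members are convex-cocompact by Proposition \ref{prop:convex}. So Theorem \ref{thm:criterion} applies.
\end{proof}

\subsection{$\ell^2$-independence}

This section is devoted to the following statement.

\begin{thm}\label{thm:extension}
For every $o \in \D^k$, the subgroup $S=\stab(o)$ is $\ell^2$-independent in $G$.
\end{thm}

We will view cocycles as functions on the group, and extend them from $S$ to $G$ with the help of a cut-off function.

A subset of $G$ is \emph{small} if its inverse is well-ordered. Finite unions and finite products of small sets are small. For $\phi : G \to \Q$ and $h \in G$, set
$$\partial_h\phi=\{x \in G \mid \phi(xh) \neq \phi(x)\}.$$
We say that $\phi$ is \emph{tame} if $\partial_h\phi$ is small for every $h$. Since $\partial_{hh'}\phi \subset \partial_h\phi \cup (\partial_{h'}\phi)h^{-1}$, it is enough to check this for $h$ in a symmetric generating set.

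\begin{fact}\label{fact:tame}
If $\phi$ is tame, then $c_\phi(h)=\sum_{x \in G}(\phi(xh)-\phi(x))x^{-1}$ defines a cocycle $c_\phi \in Z^1(G)$. Conversely, if $c \in Z^1(G)$, then $\phi=\tau \circ c$ is tame and $c=c_\phi$.
\end{fact}

\noindent
Indeed, substituting $xh$ for $x$ gives $hc_\phi(h')=\sum_x(\phi(xhh')-\phi(xh))x^{-1}$, which yields the cocycle identity. Conversely, $\tau(c(xh))-\tau(c(x))=\tau(xc(h))$ is the coefficient of $x^{-1}$ in $c(h)$.

\medskip
Our next lemma says that $M(\h)$ is closed for the pairing $(u,w) \mapsto \tau(uw)$.

\begin{lemma}\label{lem:closed}
Let $\h$ be a halfspace and $v \in \K \setminus M(\h)$. There exists $w \in \K$ such that $\tau(vw)=1$ and $\tau(uw)=0$ for every $u \in M(\h)$.
\end{lemma}

\begin{proof}
Let $H$ be the stabiliser of $\h$. By Lemma \ref{lem:interface}, the series $v'=P_{A(\h^*)}(v)$ does not belong to $W(\h)$, and $U=W(\h)+\K_Hv'$ is finite-dimensional over $\K_H$. By Lemma \ref{lem:lead}, the leading terms of the non-zero elements of $U$ lie in finitely many cosets $Hg_1, \ldots, Hg_m \subset A(\h^*)$. The left $\K_H$-linear map
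$$\Lambda : \K \to \K_H^m, \qquad u \mapsto \big(P_H(ug_1^{-1}), \ldots, P_H(ug_m^{-1})\big)$$
is therefore injective on $U$ and zero on $\K_{A(\h)}$. So $\Lambda(v) \notin \Lambda(M(\h))$. Hence there exist $\kappa_1, \ldots, \kappa_m \in \K_H$ such that $\sum_j P_H(ug_j^{-1})\kappa_j$ equals $1$ for $u=v$ and $0$ for $u \in M(\h)$. As $P_H$ is right $\K_H$-linear, this sum is $P_H(uw)$, where $w=\sum_j g_j^{-1}\kappa_j$.
\end{proof}

Now fix $o$ and $S=\stab(o)$, and choose the developing map so that $f(x_0)=o$. Let $Y$ be the convex hull of $Sx_0$. By Proposition \ref{prop:convex}, $S$ is finitely generated, and there is an $S$-equivariant map $\lambda : Y \to S$ with finite fibres and $\lambda(x_0)=1$. Define $\pi : G \to S$ by applying $\lambda$ to the gate of $xx_0$ in $Y$. This map satisfies $\pi(sx)=s\pi(x)$ for $s \in S$, and it is the identity on $S$. Because the gate map is $1$-Lipschitz, the set $\{\pi(x)^{-1}\pi(xh) \mid x \in G\}$ is finite for each $h \in G$.

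\begin{lemma}\label{lem:cutoff}
There exists a tame function $\psi : G \to \{0,1\}$ which is constant on each coset $xS$, equals $1$ on $S$, and vanishes on $\pi^{-1}(1) \setminus \{1\}$.
\end{lemma}

\begin{proof}
Call \emph{linear} any function of the form
$$\phi(y)=\tau\big((y \ast o-q)_i\,w\big), \qquad q \in \D^k, \ w \in \K, \ 1 \leq i \leq k.$$
For such a function, $\phi(yh)-\phi(y)$ is the coefficient of $y^{-1}$ in $(h \ast o-o)_i\,w$. So $\phi$ is tame and constant on each coset $yS$. It suffices to find finitely many linear functions, all non-zero at $1$, such that every $x \in \pi^{-1}(1) \setminus \{1\}$ is a zero of one of them. Indeed, we can then take for $\psi$ the indicator function of the set where none of them vanishes.

By Lemma \ref{lem:witness}, there is $\rho$ such that all the witnesses of $o$ lie in the $\rho$-neighbourhood of $Y$. Let $x \in \pi^{-1}(1) \setminus \{1\}$, and let $y$ be the gate of $xx_0$, which belongs to the finite set $\lambda^{-1}(1)$. We distinguish two cases.

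First, suppose that $d(y,xx_0) \leq \rho+N+1$. There are finitely many such elements $x$. Since $x \notin S$, some coordinate $v=(o-x \ast o)_i$ is non-zero. The linear function given by $q=x \ast o$ and $w=v^{-1}$ equals $1$ at $1$ and vanishes at $x$.

Next, suppose that $d(y,xx_0) \geq \rho+N+2$. On a geodesic from $y$ to $xx_0$, consider the subsegment of length $N+1$ starting at distance $\rho+1$ from $y$. It lies outside the $\rho$-neighbourhood of $Y$, so it is not a witness of $o$. Hence it is crossed by a hyperplane which is not critical for $o$. Label its halfspaces so that $xx_0 \in \h$ and $Y \subset \h^*$. As $o=f(x_0) \in V(\h^*)$, we have $o \notin V(\h)$. Only finitely many halfspaces $\h$ arise in this way, since their hyperplanes cross $B(y,\rho+N+2)$. For each of them, choose $q \in f(\h)$ and an index $i$ with $(o-q)_i \notin M(\h)$, and let $w$ be given by Lemma \ref{lem:closed} for $v=(o-q)_i$. The resulting linear function equals $1$ at $1$. It vanishes on the whole of $A(\h)$, because $z \ast o=f(zx_0) \in q+M(\h)^k$ for $z \in A(\h)$.
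\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
By Fact \ref{fact:basis}, it suffices to extend to $G$ a cocycle $c \in Z^1(S)$ with values in $\K_S$. By Fact \ref{fact:tame} applied to $S$, we have $c=c_\phi$ for a tame function $\phi : S \to \Q$.

Let $\Sigma$ be a finite symmetric generating set of $G$ which contains a generating set of $S$. Set
$$B=\{\pi(x) \mid x \in G \text{ and } \phi(\pi(xh)) \neq \phi(\pi(x)) \text{ for some } h \in \Sigma\} \subset S.$$
Since $\pi(x)^{-1}\pi(xh)$ takes finitely many values, $B$ is contained in finitely many sets $\partial_t\phi$ with $t \in S$. So $B$ is small. With $\psi$ as in Lemma \ref{lem:cutoff}, define
$$\eta(x)=\prod_{b \in B}\psi(b^{-1}x) \in \{0,1\}, \qquad \Phi(x)=\eta(x)\,\phi(\pi(x)).$$
The function $\eta$ is constant on each coset $xS$ and equals $1$ on $S$. It is tame, because $\partial_h\eta \subset B \cdot \partial_h\psi$. Moreover, if $x \notin S$ and $b=\pi(x) \in B$, then $b^{-1}x \in \pi^{-1}(1) \setminus \{1\}$, so $\eta(x)=0$.

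Let $h \in \Sigma$ and $x \in \partial_h\Phi \setminus \partial_h\eta$. Then $\eta(x)=1$ and $\pi(x) \in B$. By the previous sentence $x \in S$, so $x=\pi(x) \in B$. Thus
$$\partial_h\Phi \subset \partial_h\eta \cup B \qquad \text{for every } h \in \Sigma.$$
This shows that $\Phi$ is tame. For $h \in \Sigma \cap S$, it also shows that $\partial_h\Phi \subset S$, so $\Phi$ is constant on every coset $xS$ other than $S$. Finally, $\Phi$ agrees with $\phi$ on $S$. The formula of Fact \ref{fact:tame} now gives $c_\Phi(s)=c_\phi(s)$ for every $s \in S$.
\end{proof}

\subsection{Applications to special groups and graph braid groups}

We can now prove the theorems of the introduction. Each special group is given a bi-order, and acts on the universal cover of its cube complex.

\begin{proof}[Proof of Theorem \ref{thm:canonical}]
By Fact \ref{fact:basis}, we can choose for $c_1, \ldots, c_k$ a $\D$-valued basis of $Z^1(G)$. Let $H \neq 1$ satisfy $\bb(H)=0$. By Fact \ref{fact:betti}, each $c_i$ restricts to a coboundary $h \mapsto (1-h)p_i$ on $H$, and $p_i=(1-h)^{-1}c_i(h) \in \D$ for $h \neq 1$. So $H$ fixes the point $(p_1, \ldots, p_k)$.

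Conversely, let $S \neq 1$ be the stabiliser of a point. The restrictions of the $c_i$ to $S$ are coboundaries, and they span $Z^1(S)$ by Theorem \ref{thm:extension}. So $\bb(S)=0$.

In view of Fact \ref{fact:fixed}, it follows that $\mathcal{P}$ is exactly the set of non-cyclic point-stabilisers, and that the first assertion holds. The other two are given by Propositions \ref{prop:convex} and \ref{prop:finite} and Theorem \ref{thm:affineRH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $G_0 \leq G$ be a special subgroup of finite index, so that $\bb(G_0)=[G:G_0]\,\bb(G)$. If this number is positive, the peripheral subgroups of $G_0$ given by Theorem \ref{thm:canonical} are proper. Relative hyperbolicity is a quasi-isometry invariant \cite{Drutu}, so $G$ is relatively hyperbolic. If it is zero and $G$ is infinite, Theorem \ref{thm:fibre} applies to $G_0$.
\end{proof}

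\begin{proof}[Proof of Theorem \ref{thm:closure}]
Let $Z \subset Z^1(G)$ be the space of cocycles vanishing on $H$. Choose for $c_1, \ldots, c_k$ a $\D$-valued basis of $Z$, and set $\overline{H}=\stab(0)$. This is the common zero set of the elements of $Z$, and it contains $H$. It is malnormal, convex-cocompact and $\ell^2$-independent by Fact \ref{fact:fixed}, Proposition \ref{prop:convex} and Theorem \ref{thm:extension}. By Proposition \ref{prop:finite} and Theorem \ref{thm:affineRH}, it belongs to a finite collection relative to which $G$ is hyperbolic.

It remains to check the extremal property. Set $m=\dim Z^1(G)-\dim Z$, the rank of the restriction $Z^1(G) \to Z^1(H)$. The restriction $Z^1(G) \to Z^1(\overline{H})$ is surjective with kernel $Z$, so $\dim Z^1(\overline{H})=m$. Now let $H \leq L \leq G$. The restriction to $H$ factors through $Z^1(L)$, so $\dim Z^1(L) \geq m$. If equality holds, then $Z^1(L) \to Z^1(H)$ is injective, so every element of $Z$ vanishes on $L$, and $L \leq \overline{H}$. We conclude by Fact \ref{fact:betti}.
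\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:braid}]
The first assertion follows from Theorems \ref{thm:canonical} and \ref{thm:fibre}. For the second, subdividing $\Gamma$ changes neither $B_2(\Gamma)$ nor the two sides of the inequality. After sufficient subdivision, $B_2(\Gamma)$ is the fundamental group of a nonpositively curved square complex whose cells are the unordered pairs of disjoint closed cells of $\Gamma$ \cite[Section 3]{GenBraid}. If $\Gamma$ has $a$ vertices and $b$ edges, the Euler characteristic of this complex is
\begin{align*}
\chi &= \binom{a}{2}-b(a-2)+\binom{b}{2}-\sum_v\binom{\deg v}{2} \\
&= \frac12\Big((\beta-1)(\beta-2)-\sum_v(\deg v-1)(\deg v-2)\Big).
\end{align*}
If $\chi<0$, the group is infinite and $\chi=b_2^{(2)}-\bb$ \cite{Luck}. So $\bb>0$, and Theorem \ref{thm:positive} applies.
\end{proof}

\begin{ex}
Let $\Lambda$ be a simplicial graph with $m$ vertices, made of three internally disjoint paths between two vertices, and let $\Gamma$ be the cone over $\Lambda$. Then $\beta=m+1$, and the two sides of the inequality of Theorem \ref{thm:braid} are $m(m-1)$ and $m(m-1)+10$. So $B_2(\Gamma)$ is relatively hyperbolic. If one of the three paths has at least three interior vertices, then the cycle formed by the other two is disjoint from a fan containing two triangles. In that case $B_2(\Gamma)$ contains $\mathbb{F}_2 \times \Z$, so it is not toral relatively hyperbolic.
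\end{ex}

\section{Open questions}

Theorem \ref{thm:positive} reduces Genevois' question to the groups which virtually algebraically fibre. The case of two particles remains particularly attractive.

\begin{question}
Which groups $B_2(\Gamma)$ with $\bb=0$ are relatively hyperbolic?
\end{question}

The peripheral subgroups of Theorem \ref{thm:canonical} are defined algebraically, and it would be useful to locate them in the configuration space.

\begin{problem}
Describe the collection $\mathcal{P}$ of $B_2(\Gamma)$ in terms of $\Gamma$.
\end{problem}

Propositions \ref{prop:convex} and \ref{prop:finite} and Theorem \ref{thm:extension} hold for every admissible action of a bi-orderable group. Beyond the existence of the order, specialness enters the proof of Theorem \ref{thm:canonical} only through Theorem \ref{thm:criterion}. Cocompactness, on the other hand, is used throughout.

\begin{question}
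Let $G$ be a finitely presented subgroup of a right-angled Artin group with $\bb(G)>0$. Is $G$ relatively hyperbolic?
\end{question}

\addcontentsline{toc}{section}{References}

{\footnotesize
\begin{thebibliography}{JZLA20}

\bibitem[Ago08]{AgolRFRS} I. Agol. Criteria for virtual fibering. \emph{J. Topol.} 1 (2008).

\bibitem[Ago13]{AgolHaken} I. Agol. The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning). \emph{Doc. Math.} 18 (2013).

\bibitem[AJZ22]{AJZ} Y. Antol\'in and A. Jaikin-Zapirain. The Hanna Neumann conjecture for surface groups. \emph{Compos. Math.} 158 (2022).

\bibitem[AO26]{AnOh} B. H. An and S. Oh. Cubical structures and the large-scale geometry of graph braid groups. arXiv:2602.15636.

\bibitem[Ber23]{Berlyne} D. Berlyne. Graph of groups decompositions of graph braid groups. \emph{Internat. J. Algebra Comput.} 33 (2023).

\bibitem[BHS17]{BHS} J. Behrstock, M. Hagen and A. Sisto. Thickness, relative hyperbolicity, and randomness in Coxeter groups (with an appendix written jointly with P.-E. Caprace). \emph{Algebr. Geom. Topol.} 17 (2017).

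\bibitem[CW04]{CW} J. Crisp and B. Wiest. Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups. \emph{Algebr. Geom. Topol.} 4 (2004).

\bibitem[DR97]{DR} G. Duchamp and C. Reutenauer. Un crit\`ere de rationalit\'e provenant de la g\'eom\'etrie non commutative. \emph{Invent. Math.} 128 (1997).

\bibitem[Dru09]{Drutu} C. Dru\c{t}u. Relatively hyperbolic groups: geometry and quasi-isometric invariance. \emph{Comment. Math. Helv.} 84 (2009).

\bibitem[DT92]{DT} G. Duchamp and J.-Y. Thibon. Simple orderings for free partially commutative groups. \emph{Internat. J. Algebra Comput.} 2 (1992).

\bibitem[Gen21a]{GenRH} A. Genevois. Algebraic characterisation of relatively hyperbolic special groups. \emph{Israel J. Math.} 241 (2021).

\bibitem[Gen21b]{GenBraid} A. Genevois. Negative curvature in graph braid groups. \emph{Internat. J. Algebra Comput.} 31 (2021).

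\bibitem[Hag23]{Haglund} F. Haglund. Isometries of CAT(0) cube complexes are semi-simple. \emph{Ann. Math. Qu\'e.} 47 (2023).

\bibitem[Hug70]{Hughes} I. Hughes. Division rings of fractions for group rings. \emph{Comm. Pure Appl. Math.} 23 (1970).

\bibitem[HW08]{HW} F. Haglund and D. Wise. Special cube complexes. \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem[JZ21]{JZuniv} A. Jaikin-Zapirain. The universality of Hughes-free division rings. \emph{Selecta Math.} 27 (2021).

\bibitem[JZ24]{JZrigid} A. Jaikin-Zapirain. Free groups are $L^2$-subgroup rigid. Preprint, 2024.

\bibitem[JZLA20]{JZLA} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez. The strong Atiyah and L\"uck approximation conjectures for one-relator groups. \emph{Math. Ann.} 376 (2020).

\bibitem[Kie20]{Kielak} D. Kielak. Residually finite rationally solvable groups and virtual fibring. \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem[Lin93]{Linnell} P. Linnell. Division rings and group von Neumann algebras. \emph{Forum Math.} 5 (1993).

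\bibitem[Lin25]{Linton} M. Linton. The geometry of subgroups of mapping tori of free groups. Preprint, 2025.

\bibitem[L\"uc02]{Luck} W. L\"uck. \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}. Springer, 2002.

\bibitem[Min12]{Mineyev} I. Mineyev. Submultiplicativity and the Hanna Neumann conjecture. \emph{Ann. of Math.} 175 (2012).

\bibitem[Neu49]{Neumann} B. H. Neumann. On ordered division rings. \emph{Trans. Amer. Math. Soc.} 66 (1949).

\bibitem[Osi15]{Osin} D. Osin. On acylindrical hyperbolicity of groups with positive first $\ell^2$-Betti number. \emph{Bull. Lond. Math. Soc.} 47 (2015).

\bibitem[PT11]{PT} J. Peterson and A. Thom. Group cocycles and the ring of affiliated operators. \emph{Invent. Math.} 185 (2011).

\bibitem[Sag95]{Sageev} M. Sageev. Ends of group pairs and non-positively curved cube complexes. \emph{Proc. London Math. Soc.} 71 (1995).

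\end{thebibliography}}

\end{document}
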